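# Stochastic acceleration at fixed coupling: the $t^{2/5}$ law for classical and quantum particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A classical or quantum particle moves in $\mathbb R^d$ in a smooth isotropic random potential with finite range of dependence in space and time. For Gaussian and Poissonian potentials of any strength, we prove that the mean kinetic energy is asymptotic to an explicit multiple of $t^{2/5}$. The mean square displacement is asymptotic to a multiple of $t^2$ for $d\ge2$ and has order $t^{12/5}$ for $d=1$. These exponents were predicted in 1991–92. For $d\ge2$ we also find the limit laws of the momentum and the position. No weak-coupling or semiclassical limit is taken.

## 1. Introduction

### 1.1 The problem and previous results

Let $V(t,x)$ be a stationary random field. Consider
$$\dot X_t=P_t,\quad \dot P_t=-\nabla V(t,X_t)\qquad(\hbar=0),$$
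$$i\hbar\,\partial_t\psi_t=-\tfrac{\hbar^2}{2}\Delta\psi_t+V(t,\cdot)\psi_t\qquad(\hbar>0).$$
The stochastic acceleration problem asks how fast the particle gains energy and spreads.

For finite correlation time, Golubović, Feng and Zeng [1] predicted $\mathbb E|P_t|^2\sim t^{2/5}$ and $\mathbb E|X_t|^2\sim t^{12/5}$ in $d=1$, and exponents $1/2$ and $9/4$ in $d\ge2$. Rosenbluth [2] argued that in $d\ge 2$ the exponents are $2/5$ and $2$. Numerics and formal analysis support Rosenbluth; see Aguer, De Bièvre, Lafitte and Parris [3] and the Fokker–Planck theory in [4].

To my knowledge, the best rigorous results are the following.

* Soret and De Bièvre [5] replace the classical dynamics by a Markov chain that ignores recollisions. For $d>5$ they bound the speed between multiples of $t^{1/5\pm\varepsilon}$, with probability tending to one as the initial speed tends to infinity.
* Erdoğan, Killip and Schlag [6] obtain energy growth $t^{1/2}$ for a quantum particle on the circle. Their potential is an even trigonometric polynomial times a Markov process, at small coupling. Clark and Schenker [7] conjecture a limit law for a related model.
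* Kinetic equations have been derived in weak-coupling limits, for example in [8, 9]. These do not control $t\to\infty$ for a fixed potential.

Different laws are known for non-gradient forces in $d\ge4$ [10], for potentials white in time [11], and on the lattice [12]. Growth of Sobolev norms for another class of random potentials, going back to Bourgain, is studied in [13].

I know of no proof of the $t^{2/5}$ law for either equation above, in any dimension.

### 1.2 Results

Fix $d\ge1$ and $\hbar\ge0$. Let $V$ be a real, smooth, centered random field on $\mathbb R^{1+d}$ such that:

* **(H1)** its law is invariant under space-time translations and under $x\mapsto Ox$, $O\in O(d)$;
* **(H2)** $V(0)$ and all its derivatives have finite moments of all orders;
* **(H3)** its restrictions to two sets at distance at least $1$ are independent.

Any finite range reduces to $1$ by rescaling $t$, $x$ and $\hbar$.

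If $\hbar>0$, let $\psi_0$ be a deterministic normalized Schwartz function. Then $X_t$ and $P_t$ denote variables with the position and momentum distributions of $\psi_t$, averaged over $V$. If $\hbar=0$, let $(X_0,P_0)$ be independent of $V$ with all moments finite, and let $P_0$ have a bounded density. In both cases $n_0$ is the density of $P_0$.

Put $R(z)=\mathbb E\,V(0)V(z)$ and $\hat R(\omega,k)=\int R\,e^{i\omega t-ik\cdot x}\,dt\,dx\ge0$. Define
$$\kappa=-\frac12\int_{\mathbb R}\partial_t^2R(0,se_1)\,ds=\frac1{2(2\pi)^d}\int_{\mathbb R\times e_1^\perp}\omega^2\hat R(\omega,\eta)\,d\omega\, d\eta$$
and, for $d\ge2$,
$$\beta=-\frac12\int_{\mathbb R}\partial_{x_2}^2R(0,se_1)\,ds=\frac1{2(2\pi)^d}\int_{\mathbb R\times e_1^\perp}\eta_2^2\,\hat R(\omega,\eta)\,d\omega\, d\eta .$$
For $d\ge2$ both constants are positive unless $V\equiv0$.

We isolate a qualitative escape property:
$$\lim_{T\to\infty}\frac1T\int_0^T\mathbb P(|P_t|\le r)\,dt=0\quad\text{for every }r.\tag{E}$$

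**Theorem 1.** *Assume (H1)–(H3), (E) and $\kappa>0$. As $t\to\infty$:*

*(a) $|P_t|^5/(25\kappa t)$ converges in law to the Gamma distribution of shape $d/5$, and for every $s>0$,*
$$\mathbb E|P_t|^s\sim\frac{\Gamma((d+s)/5)}{\Gamma(d/5)}\,(25\kappa t)^{s/5}.$$
*If $d\ge2$, then $t^{-1/5}P_t$ converges to the law with density proportional to $e^{-|p|^5/(25\kappa)}$.*

*(b) If $d\ge2$, then with $c_*=5\sqrt{\kappa/(d(d-1)\beta)}$,*
$$\mathbb E|X_t|^2\sim\frac{5d\kappa}{(d-1)\beta}\,t^2,\qquad \mathbb E\,e^{i\lambda\cdot X_t/t}\to\big(\cosh c_*|\lambda|\big)^{-d/5}.$$

*(c) If $d=1$, then $ct^{12/5}\le\mathbb E|X_t|^2\le Ct^{12/5}$ for large $t$, with $c>0$.*

We prove (E) for the standard models. Let $v\in C_c^\infty(\mathbb R^{1+d})$ be real, nonzero and radial in $x$. Let $Y$ be one of the following.

* **(G)** A centered stationary Gaussian field with covariance $v$, supported in the unit ball.
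* **(P)** A shot noise $\sum_i a_iv(z-z_i)$, with $v$ supported in the ball of radius $1/2$. The $z_i$ form a homogeneous Poisson process. The $a_i$ are bounded i.i.d. marks, and $0$ is an accumulation point of the support of their law.

Let $\Theta:\mathbb R\to\mathbb R$ satisfy $\Theta'\in C_b^\infty$ and $\Theta'(0)\neq0$. Examples are any nonzero multiple of $y$, and $\tanh y$.

**Theorem 2.** *Let $V=\Theta(Y)-\mathbb E\Theta(Y)$. In the single case $d=1$, $\hbar=0$, assume also $\int v\ne0$. Then (H1)–(H3) and (E) hold.*

In particular, for $d\ge2$ Theorem 1 holds for every nonzero stationary isotropic Gaussian potential with smooth compactly supported covariance. The limits do not depend on $\hbar$. Part (a) gives the exact asymptotics of $\mathbb E\|\psi_t\|_{H^s}^2$ for all $s>0$. In $d=1$ we determine only the order of the displacement.

### 1.3 Method

The starting point is Gomez's analysis of open random waveguides [14]. He applies perturbed test functions (see also [15]) to a norm-preserving random evolution with a continuum of modes. This gives closed equations for mean mode powers, which become a diffusion equation at high frequency.

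Here the modes are plane waves and the potential is not small. We therefore take both steps at once, with the inverse momentum as the small parameter. A fast particle crosses a correlation cell in time $1/|p|$, so each further corrector gains $|p|^{-1/2}$ (Section 3). Two cancellations show that multiple scattering does not change the leading radial diffusion (Section 4). At low momenta the expansion gives nothing, but its remainder is controlled by stationarity and (E) (Section 2). Property (E) follows from a rigidity argument (Section 7).

## 2. Observables

Write $\langle p\rangle=(1+|p|^2)^{1/2}$.

**Well-posedness.** By (H1), (H2) and Sobolev embedding on unit cubes, each variable $\sup_{|t|\le T,\,x}\langle x\rangle^{-\varepsilon}|\partial^\gamma V|$, $\varepsilon>0$, has all moments. Let $K$ bound finitely many of them, with $\varepsilon=1/2$. Classical trajectories are bounded on $[0,T]$ by $C_T(1+|X_0|+|P_0|+K^2)$.

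For $\hbar>0$ put $N_n=\sum_{|\alpha|+|\gamma|\le n}\|x^\alpha\partial^\gamma\psi_t\|$. Commuting with the Hamiltonian gives
$$\dot N_n\le C\big(N_n+K\sqrt{N_nN_{n-1}}\big)\le C'(N_n+K^2N_{n-1}).$$
Apply this to spatial cutoffs of $V$ and pass to the limit. We obtain a unitary propagator $U(t,s)$ that preserves Schwartz space, with seminorm bounds polynomial in $K$. These bounds justify the differentiations under $\mathbb E$ below.

**Notation.** For $\hbar>0$ let $P=-i\hbar\nabla$ and use the quantization $\mathrm{Op}(\varphi(x)f(p))=\varphi(x)f(P)$. For a random symbol $a(t,x,p)$ set
$$\mathcal E_t[a]=\mathbb E\,(\psi_t,\mathrm{Op}(a(t))\psi_t),\qquad \|a\|_t^2=\mathbb E\|\mathrm{Op}(a(t))\psi_t\|^2 .$$
For $\hbar=0$ set $\mathcal E_t[a]=\mathbb E\,a(t,X_t,P_t)$ and $\|a\|_t^2=\mathcal E_t[|a|^2]$. In both cases
$$|\mathcal E_t[\varphi(x)a]|\le\|\varphi\|_t\|a\|_t .$$
Put $M_\nu(t)=\mathbb E\langle P_t\rangle^\nu$.

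An *observable* is a random operator if $\hbar>0$, and a random function on phase space if $\hbar=0$. It is *covariant* if translating the field in space translates the observable. Let $\zeta(x)$ be the indicator of $[0,1]^d$ and $\zeta_y=\zeta(\cdot-y)$. For covariant $A$ define the Hilbert–Schmidt norm per unit volume,
$$\|A\|_*^2=(2\pi\hbar)^d\,\mathbb E\|\zeta A\|_{HS}^2\quad(\hbar>0),\qquad \|A\|_*^2=\mathbb E\!\int\zeta|A|^2\,dx\,dp\quad(\hbar=0).$$
If $A$ has symbol $a$, then $\|A\|_*^2=\mathbb E\int|a(x=0,p)|^2dp$.

**Lemma 1.** *For covariant $A$ and every $t$, $\|A\|_t^2\le\|n_0\|_\infty\|A\|_*^2$.*

*Proof.* Let $\hbar>0$ and $U=U(t,0)$. By stationarity,
$$\|A\|_t^2=\int\mathbb E\|\zeta_yAU\psi_0\|^2dy=\int\mathbb E\|\zeta AU\psi_0(\cdot+y)\|^2dy .$$
The integral over $y$ of the projections onto $\psi_0(\cdot+y)$ is $(2\pi\hbar)^dn_0(P)$. Also $\|\zeta AU\|_{HS}=\|\zeta A\|_{HS}$. This gives the bound.

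Let $\hbar=0$, with flow $\phi_t$. The same translation gives $\|A\|_t^2=\mathbb E\int(\zeta|A|^2)(\phi_t(y,p))\,n_0(p)\,dy\,dp$. Now use Liouville's theorem. ∎

We use two classes of symbols.

* $\Sigma^\mu$ consists of deterministic $f(p)$ with $|\partial^\gamma f|\le C_\gamma\langle p\rangle^{\mu-|\gamma|}$.
* $S^\mu$ consists of random $a(t,x,p)$, covariant under space-time translations, with $\|\partial_{x,p}^\gamma a(0,0,p)\|_{L^q(\mathbb P)}\le C_{\gamma,q}\langle p\rangle^\mu$ for all $\gamma$ and all $q<\infty$.

**Lemma 2.** *Let $a\in S^\mu$ and $\nu>\mu$. Uniformly in $t$,*
$$|\mathcal E_t[a]|\le C(1+M_\nu(t)),\qquad\|a\|_t^2\le C(1+M_{2\nu}(t)).$$
*If $\mu<0$ and (E) holds, then $\int_0^T\|a\|_t\,dt=o(T)$.*

*Proof.* We use the Sobolev form of the Calderón–Vaillancourt theorem [16]: there is $k$ such that $|\partial^\gamma a|\le\langle p\rangle^\nu$ for $|\gamma|\le k$ implies uniform bounds for $\mathrm{Op}(a):H^\nu\to L^2$ and $H^{\nu/2}\to H^{-\nu/2}$.

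Call $(x,p)$ good if all derivatives of $a$ of order at most $k$ are bounded by $\langle p\rangle^\nu$ on the unit ball around it. Let $\vartheta$ be the indicator of the good set, convolved with a nonnegative mollifier supported in the unit ball. Then $\vartheta a$ satisfies deterministic bounds of order $\nu$. Hence
$$|\mathcal E_t[\vartheta a]|\le CM_\nu(t),\qquad \|\vartheta a\|_t^2\le CM_{2\nu}(t).$$
Sobolev embedding and Markov's inequality give $\mathbb P(\vartheta(x,p)\ne1)\le C_q\langle p\rangle^{-q}$ for all $q$. So $a'=(1-\vartheta)a$ has $\|a'\|_*<\infty$. Lemma 1 now gives the first two claims.

If $\mu<0$, take $\nu<0$. By (E), $M_{2\nu}$ has Cesàro limit zero. Approximate $a'(0,0,\cdot)$ in $L^2(dp\otimes\mathbb P)$ by finite sums of terms $b\,g(p)$, where $b$ is a bounded random variable and $g$ is bounded with compact support. Extend $b$ covariantly. Then $\|bg\|_t^2\le\|b\|_\infty^2\,\mathbb E|g(P_t)|^2$, which has Cesàro limit zero. Lemma 1 bounds the approximation error uniformly in $t$. ∎

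## 3. Correctors

The time derivative of a symbol along the dynamics is $\partial_t+\mathcal T+\mathcal K_t$. Here $\mathcal T=p\cdot\nabla_x-\frac{i\hbar}2\Delta_x$, so that
$$\mathcal Te^{iq\cdot x}=i\Omega_q(p)e^{iq\cdot x},\qquad\Omega_q(p)=q\cdot p+\tfrac\hbar2|q|^2 .$$
The operator $\mathcal K_t$ represents $\frac i\hbar[V(t),\cdot\,]$, or $-\nabla V\cdot\nabla_p$ if $\hbar=0$. In both cases a Fourier mode $e^{ik\cdot x}$ of $V$ acts as $e^{ik\cdot x}\delta_k$, where
$$\delta_k=-ik\cdot\nabla_p\,I_k,\qquad I_kf(p)=\int_0^1f(p+\theta\hbar k)\,d\theta .$$

Let $QZ=Z-\mathbb EZ$. For $f\in\Sigma^m$ define $\xi_0=f$ and
$$\xi_n(t)=\int_0^1e^{u\mathcal T}Q\,\mathcal K_{t+u}\,\xi_{n-1}(t+u)\,du.\tag{1}$$

### 3.1 Explicit form

For $u\in[0,1]^n$ and $k\in\mathbb R^{nd}$ put
$$s_j=u_1+\dots+u_j,\qquad q_j=k_j+\dots+k_n,\qquad E_j=e^{iu_j\Omega_{q_j}(p)} .$$
An *amplitude of order $\mu$* is a function $A=e^{ip\cdot\sum_j s_jk_j}\sigma(u,k,p)$ with
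$$|\partial_k^\alpha\partial_p^\gamma\sigma|\le C_{\alpha\gamma}\langle k\rangle^{C_{\alpha\gamma}}\langle p\rangle^{\mu-|\gamma|}.$$
The order is preserved by multiplication by polynomials in $k$, by $\nabla_p$, and by shifts $p\mapsto p+\theta\hbar k_j$. Hence it is preserved by $\delta_{k_j}$. When the oscillating factor is absent, $\delta_{k_j}$ lowers the order by one. Since $\sum u_jq_j=\sum s_jk_j$, the recursion
$$B_{n+1}=f,\qquad B_j=E_j\,\delta_{k_j}B_{j+1}$$
produces amplitudes of order $m-1$ for $j\le n$. Here $B_j$ is viewed as an amplitude with $u_1=\dots=u_{j-1}=0$.

Let $\Psi(z_1,\dots,z_n)$ be smooth, with all derivatives growing at most at a fixed polynomial rate in the space variables. Let $[A|\Psi]$ be the result of applying the Fourier multiplier $A$, with $k_j=-i\nabla_{x_j}$, to $\Psi$ and evaluating at $z_j=(t+s_j,x)$. Explicitly,
$$[A|\Psi]=\int w(u,y,p)\,\big((1-\Delta)^L\Psi\big)\big((t+s_j,\;x+s_jp-y_j)_{j\le n}\big)\,dy,\tag{2}$$
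where $w$ is the inverse Fourier transform of $\langle k\rangle^{-2L}\sigma$. For any $L'$, taking $L$ large gives
$$|\partial_p^\gamma w|\le C\langle y\rangle^{-L'}\langle p\rangle^{\mu-|\gamma|},\qquad|\gamma|\le L'.\tag{3}$$

Let $\Phi_n=V(z_1)\,Q\,V(z_2)\,Q\cdots Q\,V(z_n)$, where each $Q$ acts on everything to its right. Then
$$\xi_n=\int[B_1|Q\Phi_n]\,du,\qquad \mathcal K\xi_{n-1}=\int[\delta_{k_1}B_2|\Phi_n]_{u_1=0}\,du_2\cdots du_n .\tag{4}$$
For spatial cutoffs of $V$, this and the commutator identities above follow from Fourier inversion. The cutoffs are removed by dominated convergence in (2). Formula (2) also shows that these symbols preserve Schwartz space, with bounds that have all moments.

### 3.2 Estimates

Join two space-time points if their distance is at most $1$, and call the connected components *clusters*. The function $b_n=\mathbb E\Phi_n$ is a signed sum of products of moments of $V$. By (H1)–(H3), it and each of its derivatives have these properties:

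* they are bounded, and vanish if some point is isolated;
* they are locally invariant under translation of any one cluster;
* for ordered times, they vanish if $t_{j+1}-t_j\ge1$ for some $j$.

For the last property, note that $Z=Q\Phi_{n-j}(z_{j+1},\dots,z_n)$ is then centered and independent of the earlier factors. Thus $\Phi_n=V(z_1)\cdots V(z_j)Z$, which has mean zero.

**Lemma 3.** *Let $A$ have order $\mu$.*

*(a) $\int[A|Q\Phi_n]\,du\in S^{\mu-n/2}$, and $\int[A|\Phi_n]_{u_1=0}\,du_2\cdots du_n\in S^{\mu+1-n/2}$.*

*(b) Let $b$ be $b_n$ or one of its derivatives. In $[A|b]$ set $u_1=0$, set $e$ further variables $u_j$ to zero, and integrate the rest. The result lies in $\Sigma^{\mu-\lceil n/2\rceil+e}$.*

*Proof.* We first count configurations. Consider $M$ points $(\tau_i,\tau_ip-y_i)$ with the $y_i$ fixed. Suppose their times are given by $M'$ distinct variables in a bounded interval, one of which may be pinned to $0$. We claim that, uniformly in $y$,
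$$\operatorname{vol}\{\text{times for which no point is isolated}\}\le C\langle p\rangle^{-(M'-\lfloor M/2\rfloor)}.\tag{5}$$
With no isolated point there are at most $\lfloor M/2\rfloor$ clusters. Identify points that share a time variable. The resulting graph has a spanning forest with at least $M'-\lfloor M/2\rfloor$ edges. Each edge confines a time difference to an interval of length $2/|p|$. Summing over the finitely many forests gives (5).

(a) Expand the $2l$-th absolute moment using (2). It involves $M=2ln$ points. The expectation of the integrand is bounded, and it vanishes if a point is isolated, because $V$ is centered. Apply (3) and (5), with $M'=2ln$ in the first case and $M'=2l(n-1)+1$ in the second. Derivatives in $x$ and $p$ fall on $w$ or on $V$ and obey the same bounds.

(b) The size bound follows from (3) and (5) with $M=n$ and $M'=n-e$. A $p$-derivative falling on $w$ gains $\langle p\rangle^{-1}$. One falling on $b$ acts as $\sum_js_j\nabla_{x_j}$. By cluster invariance we may replace $s_j$ here by $s_j-s_{j'}$, where $j'$ is a fixed member of the cluster of $j$. Within a cluster $|s_j-s_{j'}|\le C\langle y\rangle/\langle p\rangle$. So each such derivative also gains $\langle p\rangle^{-1}$, and (3) absorbs the powers of $\langle y\rangle$. ∎

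### 3.3 The basic identity

Fix an integer $N\ge\max(2,2m+1)$. When several test functions occur together, we use one $N$ for all of them. Set
$$G_nf=\mathbb E\,\mathcal K\xi_{n-1},\qquad G=\sum_{n=2}^NG_n,\qquad\chi=\sum_{n=1}^N\xi_n,\qquad\rho=\mathcal K\xi_N .$$
Note that $G_1=0$. By Lemma 3,
$$\chi\in S^{m-3/2},\qquad \rho\in S^{-1}.$$
All these objects are linear in $f$, and our bounds are uniform for $f$ in bounded subsets of $\Sigma^m$.

**Proposition 4.** *If $\varphi(x)$ is a polynomial or a plane wave, then*
$$\frac d{dt}\mathcal E_t[\varphi(f+\chi)]=\mathcal E_t\big[\varphi\,(Gf+\rho)+(\mathcal T\varphi)(f+\chi)-i\hbar\nabla\varphi\cdot\nabla_x\chi\big].\tag{6}$$

*Proof.* On the integrand of (1), $\partial_t+\mathcal T$ acts as $\partial_u$. Hence
$$(\partial_t+\mathcal T)\xi_n=\eta_n-Q\mathcal K_t\xi_{n-1},\qquad\eta_n(t)=e^{\mathcal T}Q\mathcal K_{t+1}\xi_{n-1}(t+1).$$
Summing over $n$ gives $(\partial_t+\mathcal T+\mathcal K_t)(f+\chi)=Gf+\rho+\sum_n\eta_n$.

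The symbol $\eta_n(t)$ is centered and depends only on $V$ at times $\ge t+1$. It is therefore independent of the state at time $t$, so $\mathcal E_t[\varphi\eta_n]=0$. Finally, $\mathcal K_t$ commutes with multiplication by $\varphi$, and the Leibniz rule for $\mathcal T$ gives the remaining terms. ∎

## 4. The effective generator

Let $\Delta_S=\sum_{i<j}(p_i\partial_j-p_j\partial_i)^2$ be the spherical Laplacian, and put $c_m=\kappa m(m+d-5)$.

**Proposition 5.** *The operator $G$ commutes with $O(d)$, and:*

*(i) if $d\ge2$ and $f\in\Sigma^m$, then $Gf-\beta\langle p\rangle^{-3}\Delta_Sf\in\Sigma^{m-7/2}$;*

*(ii) $G\langle p\rangle^m-c_m\langle p\rangle^{m-5}\in\Sigma^{m-11/2}$;*

*(iii) if $d=1$ and $h$ is smooth, odd and equal to $\langle p\rangle^6$ for $p\ge1$, then $Gh=12\kappa p+O(\langle p\rangle^{1/2})$.*

*Proof.* Throughout, $u_1=0$ and integrals are over the remaining $u_j$. By (4),
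$$G_nf=\operatorname{div}J_n,\qquad J_n=\int[-ik_1I_{k_1}B_2\,|\,b_n]\in\Sigma^{m-1-\lceil n/2\rceil}.\tag{7}$$
By (H1), the map $f\mapsto J_n$ is $O(d)$-equivariant. In particular, $J_n$ is parallel to $p$ when $f$ is radial.

**Step 1: the term $n=2$.** Insert $b_2=R(z_2-z_1)$ in (7) and symmetrize in $k$. Since $R$ is even in $x$ and in $t$,
$$J_2(p)=\frac1{2(2\pi)^d}\int_{-1/2}^{1/2}\!\int k\,D_kf(p_\theta)\,\hat R(k\cdot p_\theta,k)\,dk\,d\theta,$$
where $p_\theta=p+\theta\hbar k$ and $D_kf(p)=\int_{-1/2}^{1/2}k\cdot\nabla f(p+s\hbar k)\,ds$.

Write $p=r\hat p$ with $|\hat p|=1$, $r\ge1$, and $k=(\omega/r)\hat p+\eta$ with $\eta\perp p$. Then $dk=d\omega\,d\eta/r$ and $k\cdot p_\theta=\omega+\theta\hbar|k|^2$. The function $(\omega,k)\mapsto\hat R(\omega+\theta\hbar|k|^2,k)$ is Schwartz, uniformly in $\theta$. So replacing $k$ by $\eta$ at fixed $\omega$ produces errors smaller by a factor $1/r$.

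For general $f$ we have $D_kf(p_\theta)=k\cdot\nabla f(p)+O(\langle k\rangle^Cr^{m-2})$. Therefore
$$J_2=\beta r^{-1}(1-\hat p\otimes\hat p)\nabla f+O(r^{m-3}).\tag{8}$$
For $f=\langle p\rangle^m$ we have $D_kf(p_\theta)=(k\cdot p_\theta)\big(mr^{m-2}+O(\langle k\rangle^Cr^{m-3})\big)$. Substitute $\omega'=\omega+\theta\hbar|\eta|^2$. The term odd in $\theta$ integrates to zero, and we get
$$p\cdot J_2=\kappa m\,r^{m-3}+O(r^{m-4}).\tag{9}$$

**Step 2: if $n\ge3$ and $f=\langle p\rangle^m$, then $p\cdot J_n\in\Sigma^{m-4}$.** We integrate by parts at both ends of the time chain. Boundary terms at $u_j=1$ vanish by the third property of $b_n$.

*Outer end.* Since $b_n$ is translation invariant, multiples of $q_1=k_1+q_2$ contribute nothing. Modulo such multiples,
$$\Omega_{q_2}(p+\theta\hbar k_1)=-k_1\cdot p+(\tfrac12-\theta)\hbar|k_1|^2 .$$
As $\partial_{u_2}B_2=i\Omega_{q_2}B_2$, we may replace $-i(k_1\cdot p)I_{k_1}B_2$ by
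$$I_{k_1}\partial_{u_2}B_2-i\hbar|k_1|^2\int_0^1(\tfrac12-\theta)B_2(p+\theta\hbar k_1)\,d\theta .$$
Integrate by parts in $u_2$. Then $p\cdot J_n$ is a sum of bulk terms and one boundary term. The bulk terms pair averaged shifts of $B_2$, times polynomials in $k$, with $b_n$ or a derivative of it. The boundary term, at $u_2=0$, has amplitude
$$-I_{k_1}\delta_{k_2}B_3=\operatorname{div}_p\big(ik_2I_{k_1}I_{k_2}B_3\big).\tag{10}$$

*Inner end.* Write $f=F(|p|^2/2)$. Then $\delta_{k_n}f=-i\Omega_{k_n}W$, where
$$W=\int_0^1F'\big(\tfrac{1-\theta}2|p|^2+\tfrac\theta2|p+\hbar k_n|^2\big)\,d\theta .$$
The function $W$ has order $m-2$ and no oscillating factor, and $B_n=-\partial_{u_n}(E_nW)$. Integrate each of the previous terms by parts in $u_n$. In the bulk, $B_n$ is replaced by $E_nW$, of order $m-2$. At $u_n=0$ it is replaced by $W$, and $\delta_{k_{n-1}}W$ has order $m-3$.

Now apply Lemma 3(b). For (10), apply it to the amplitude inside the divergence. The divergence then lowers the order by one more.

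| Variables set to zero | Amplitude order | $e$ | Gain from divergence |
|---|---|---|---|
| neither | $m-2$ | 0 | 0 |
| $u_n$ | $m-3$ | 1 | 0 |
| $u_2$ | $m-2$ | 1 | 1 |
| $u_2$ and $u_n$, with $n\ge4$ | $m-3$ | 2 | 1 |

Every row has order $m-2-\lceil n/2\rceil\le m-4$.

The remaining term has $n=3$ and $u_2=u_3=0$. Up to sign, its amplitude is $I_{k_1}\delta_{k_2}W$. This equals $-ik_2\cdot\nabla_p[F'(|p|^2/2)]$ plus an amplitude of order $m-4$. The leading part contributes a multiple of $\mathbb E[V^2\nabla V]$, which is zero by stationarity. This completes Step 2.

**Step 3: conclusion.** If a symbol lies in some $\Sigma^\mu$ and is $O(\langle p\rangle^{\mu'})$, then it lies in $\Sigma^{\mu'+1/2}$. This follows by interpolating derivatives on rescaled dyadic shells. So the errors in (8) and (9) may be differentiated, at the cost of half an order.

By (7), $G_nf\in\Sigma^{m-4}$ for $n\ge3$. Taking the divergence of (8) proves (i).

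For $f=\langle p\rangle^m$, formula (9) and Step 2 give $\sum_nJ_n=\kappa mr^{m-4}\hat p$ modulo $\Sigma^{m-9/2}$, for $r\geq 1$. Taking the divergence proves (ii).

For (iii), let $f=h-\langle p\rangle^6$, which vanishes on $[1,\infty)$. For $p\ge2$ its amplitudes vanish unless $\hbar\sum|k_j|\ge p-1$. On $p\ge2$ they therefore satisfy the amplitude bounds of every order. By (2) and (3), $Gf$ decays rapidly as $p\to+\infty$. Now use (ii), $c_6=12\kappa$, and the oddness of $Gh$. ∎

## 5. Proof of Theorem 1(a)

**Moments.** Apply (6) with $\varphi=1$ and $f=\langle p\rangle^m$, where $m=5j\ge5$. Lemma 2 and Jensen's inequality give $|\mathcal E_t[\chi]|\le CM_m(t)^{1-1/m}$. Lemma 2 also gives $\int_0^t|\mathcal E_s[\rho]|\,ds=o(t)$. Thus
$$M_m(t)+O\big(M_m(t)^{1-1/m}\big)=c_m\int_0^tM_{m-5}\,ds+O\Big(\int_0^tM_{m-11/2}\,ds\Big)+o(t).$$
We argue by induction on $j$. The last integral is $o(t^j)$. For $j=1$ this follows from (E), and for $j\ge2$ from the induction hypothesis and Jensen's inequality. Since $c_{5j}=25\kappa j(j-1+d/5)$, we obtain
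$$M_{5j}(t)\sim\frac{\Gamma(j+d/5)}{\Gamma(d/5)}(25\kappa t)^j.\tag{11}$$
The Gamma law is determined by its moments. This proves the convergence in law, and uniform integrability gives all moments.

Lemma 2 now yields
$$\|a\|_t\le C(1+t)^{\nu/5}\qquad(a\in S^\mu,\ \nu>\mu,\ \nu\ge0).\tag{12}$$
For a deterministic $a(p)=O(\langle p\rangle^\mu)$ with $\mu\ge0$, we may take $\nu=\mu$.

**Direction.** Let $d\ge2$. Let $H$ be a homogeneous harmonic polynomial of degree $l\ge1$, and let $g=|p|^{2j}H$ with $j\ge2$. Put $m=2j+l$ and
$$f_t=g\exp\big(-\beta l(l+d-2)(T-t)\langle p\rangle^{-3}\big),\qquad t\le T.$$
Uniformly in $t$ and $T$, we have $f_t\in\Sigma^m$ and $\partial_tf_t\in\Sigma^{m-3}$. By Proposition 5(i), $(\partial_t+G)f_t\in\Sigma^{m-7/2}$, also uniformly.

For this time-dependent test function, (6) acquires the term $\partial_tf_t$ and its corrector, which lies in $S^{m-9/2}$. Integrate over $[T-L,T]$ with $L=T^{13/20}$. Since $|f_{T-L}|\le C\langle p\rangle^{m+3}/L$, (12) gives
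$$|\mathcal E_T[g]|\le CT^{m/5}\big(T^{3/5}L^{-1}+LT^{-7/10}+T^{-1/5}\big)=o(T^{m/5}).$$

Let $\pi$ be a subsequential limit law of $t^{-1/5}P_t$. We have shown that $|p|^4\pi$ has the same moments as its rotational average. It has exponential moments, so the two measures agree. As $\pi$ has no atom at $0$, it is rotation invariant. Its radial law is known, and (a) follows. ∎

## 6. Proof of Theorem 1(b) and (c)

Put $\ell(t)^2=\mathbb E|X_t|^2$. Taking $f=1$ in (6) gives
$$(\ell^2)'=2\operatorname{Re}\mathcal E_t[x\cdot p].\tag{13}$$

### 6.1 Mean square displacement for $d\ge2$

Let $\beta_1=(d-1)\beta$. An $O(d)$-equivariant vector field $g\in\Sigma^\mu$ is a radial function times $p$, so $\Delta_Sg=-(d-1)g$. By Proposition 5(i), $G(-\langle p\rangle^3g/\beta_1)-g$ is equivariant and lies in $\Sigma^{\mu-1/2}$. Iterating finitely often gives, for each $j\ge0$, a vector field $h^{(j)}\in\Sigma^{5j+4}$ with
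$$Gh^{(j)}-\langle p\rangle^{5j}p\in\Sigma^{-1},\qquad h^{(j)}+\beta_1^{-1}\langle p\rangle^{5j+3}p\in\Sigma^{5j+7/2}.\tag{14}$$

Apply (6) with $\varphi=x_i$ and $f=h^{(0)}_i$, sum over $i$, and integrate over $[0,t]$. By (12) and Lemma 2:

* the boundary terms are $O(1+\ell(t)t^{4/5})$;
* the terms $x\cdot a$ with $a\in S^{-1}$ contribute $o(t)\sup_{s\le t}\ell(s)$;
* $\mathcal E_s[p\cdot h^{(0)}]=-M_5(s)/\beta_1+O((1+s)^{9/10})$;
* the remaining corrector terms contribute $O(t^{9/5})$.

Using (11) and (13), we get
$$\tfrac12\ell(t)^2=\frac{5d\kappa}{2\beta_1}t^2+o(t^2)+o(t)\sup_{s\le t}\ell(s).$$
This gives first $\ell(t)=O(t)$, and then the stated asymptotics.

### 6.2 The limit law for $d\ge2$

Fix $\lambda\neq0$ and let $\varphi=e^{i\lambda\cdot x/T}$. For $f\in\Sigma^m$ with $m\ge4$, equations (6), (12) and Lemma 2 give
$$\mathcal E_t[\varphi f]\Big|_0^{\tau T}=\int_0^{\tau T}\mathcal E_t\big[\varphi\,(Gf+iT^{-1}(\lambda\cdot p)f)\big]dt+o\big(T^{\max(m/5,\,1)}\big),\tag{15}$$
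uniformly for $\tau\in[0,1]$. We use this three times for each $j\ge0$.

First take $f=\langle p\rangle^3g$, where $g=\big((\lambda\cdot p)^2-|\lambda|^2|p|^2/d\big)\langle p\rangle^{5j+3}$. Then $Gf+2d\beta g\in\Sigma^{5j+9/2}$, so
$$\int_0^{\tau T}\mathcal E_t[\varphi g]\,dt=o(T^{j+2}).$$

Next take $f=\lambda\cdot h^{(j)}$. Put $a=|\lambda|^2/(d\beta_1)$. By (14) and the last estimate,
$$\int_0^{\tau T}\mathcal E_t\big[\varphi\,(\lambda\cdot p)\langle p\rangle^{5j}\big]dt=\frac{ia}T\int_0^{\tau T}\mathcal E_t\big[\varphi\langle p\rangle^{5j+5}\big]dt+o(T^{j+1}).$$

Finally take $f=\langle p\rangle^{5j}$. For $j=0$ there are no correctors, and the error in (15) is $O(1/T)$. The functions $H_j(\tau)=T^{-j}\mathcal E_{\tau T}[\varphi\langle p\rangle^{5j}]$ therefore satisfy
$$H_j(\tau)=\mathbf 1_{j=0}+\int_0^\tau\big(c_{5j}H_{j-1}-aH_{j+1}\big)\,d\tau'+o(1),\tag{16}$$
where $c_0=0$.

We have $|H_j|\le T^{-j}M_{10j}(\tau T)^{1/2}$. By Arzelà–Ascoli, every sequence $T\to\infty$ has a subsequence along which all $H_j$ converge uniformly. The limits solve (16) without error, and by (11) they obey $|H_j|\le C^{j+1}j!$. Hence $\mathcal W(\tau,z)=\sum_jH_j(\tau)(-z)^j/j!$ is analytic in a fixed disc and solves
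$$\partial_\tau\mathcal W=(a-25\kappa z^2)\,\partial_z\mathcal W-5d\kappa z\,\mathcal W,\qquad\mathcal W(0,z)=1 .$$
Such a solution is unique. Characteristics determine it near $z=0$ over a time step of fixed length, analyticity determines it on the disc, and we iterate. With $\gamma=\sqrt{25\kappa a}=c_*|\lambda|$, substitution shows that
$$\mathcal W=\Big(\cosh\gamma\tau+\frac{25\kappa z}\gamma\sinh\gamma\tau\Big)^{-d/5}.$$
Setting $\tau=1$ and $z=0$ proves (b). ∎

### 6.3 Dimension one

By (13), $(\ell^2)'\le2\ell M_2^{1/2}$. So $\ell(t)=O(t^{6/5})$.

For the lower bound, apply (6) with $\varphi=x$ and $f=h$ from Proposition 5(iii). Then $\chi\in S^{9/2}$ and $ph=\langle p\rangle^7+O(\langle p\rangle^5)$. By (12) and (13),
$$\operatorname{Re}\mathcal E_t[xh]=6\kappa\,\ell(t)^2+\int_0^tM_7\,ds+O(t^{23/10}).$$
By (a), the right side is at least $ct^{12/5}$ for large $t$. The left side is at most $C\ell(t)t^{6/5}$. This proves (c). ∎

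## 7. Proof of Theorem 2

Hypotheses (H1)–(H3) are immediate. To prove (E), we show that trapped mass would produce a conserved observable determined both by the past and by the future of the field. This part follows the idea of Hopf's argument in ergodic theory. We then show that such an observable vanishes. Additive constants in $V$ do not affect the evolution of observables and are ignored.

**Step 1: a conserved observable.** Let $\alpha_{s,t}(A)=U(s,t)AU(s,t)^*$. If $\hbar=0$, let $\alpha_{s,t}(A)$ be $A$ composed with the flow from time $s$ to time $t$.

For any spatially stationary field, $\alpha_{s,t}$ preserves $\|\cdot\|_*$ on bounded covariant observables. Indeed, $\mathbb E\|\zeta A\zeta_y\|_{HS}^2=\mathbb E\|\zeta_{-y}A\zeta\|_{HS}^2$. Integrating in $y$ gives $\|A\|_*=\|A^*\|_*$, and right multiplication by a unitary preserves the norm. For $\hbar=0$, use the same translation and Liouville's theorem.

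Let $\theta_tY=Y(t+\cdot,\cdot)$. Then
$$(\mathcal U_tA)[Y]=\alpha^Y_{0,t}\big(A[\theta_tY]\big)$$
defines a unitary group on the completion, under $\|\cdot\|_*$, of the bounded covariant observables of finite norm.

Let $g=\mathbf 1_{|p|\le r}$. By the mean ergodic theorem, the averages $g_n^\pm=n^{-1}\sum_{i=0}^{n-1}\mathcal U_{\pm i}\,g$ converge to the same $\mathcal U_1$-invariant vector $Z$. By Lemma 1,
$$\frac1n\int_0^n\mathbb P(|P_t|\le r)\,dt=\int_0^1\mathcal E_0[\mathcal U_sg_n^+]\,ds\le\|n_0\|_\infty^{1/2}\|g_n^+\|_* .$$
So it suffices to prove $Z=0$.

The averages are bounded by $1$. Along a subsequence, their products with each $\zeta_y$, $y\in\mathbb Z^d$, converge almost surely in Hilbert–Schmidt norm, or in $L^2$ if $\hbar=0$. Thus $Z$ has bounded covariant representatives $Z^+$ and $Z^-$ that depend only on $Y|_{t\ge0}$ and $Y|_{t\le0}$, respectively. Invariance gives
$$Z^-[Y]=\alpha_{0,4}^Y\big(Z^+[\theta_4Y]\big)\quad\text{almost surely.}\tag{17}$$

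**Step 2: splitting the field.** We write $Y=Y^-+Y^0+Y^+$ with independent, spatially stationary summands, such that:

* $Y^-=Y$ for $t\le0$, and $Y^-=0$ for $t\ge1$;
* $Y^+=Y$ for $t\ge4$, and $Y^+=0$ for $t\le3$.

In case (G), let $Y^-$ and $Y^+$ be the conditional expectations of $Y$ given $Y|_{t\le0}$ and $Y|_{t\ge4}$. These are projections onto orthogonal Gaussian spaces, and they have smooth versions. In case (P), split the Poisson points at the times $1/2$ and $7/2$.

Let $\mathcal X$ be the separable Fréchet space of smooth functions on $[0,4]\times\mathbb R^d$ with seminorms $\sup\langle x\rangle^{-1/l}|\partial^\gamma y|$, $l\ge1$. All three summands lie in $\mathcal X$ almost surely. Put $v_2=v(\cdot-(2,0))$. The support of the law of $Y^0$ contains $\varepsilon v_2$ for a sequence of nonzero $\varepsilon\to0$, and hence also contains $0$:

* In case (G), $v_2$ is the covariance of $Y^0$ with $Y^0(2,0)=Y(2,0)$. It thus lies in the Cameron–Martin space, which is contained in the support [17].
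* In case (P), with positive probability the only point in $[1/2,7/2]\times\{|x|\le L\}$ lies near $(2,0)$ and has mark near $\varepsilon$. The contribution to $Y^0$ of the points with $|x|>L$ is independent of this event. It tends to $0$ in $\mathcal X$ as $L\to\infty$.

For fixed bounded $A$, the map $y\mapsto\alpha^y_{0,4}(A)$ is weakly continuous on $\mathcal X$. For $\hbar>0$ this follows from Duhamel's formula on Schwartz functions. For $\hbar=0$ it follows from locally uniform convergence of volume-preserving flows. By Fubini's theorem, for almost every $(Y^-,Y^+)$, identity (17) therefore holds with $Y^0$ replaced by any element of its support.

**Step 3: the observable is a function of momentum.** Take $Y^0=0$. Then (17) reads
$$\alpha^{Y^-}_{2,0}\big(Z^-[Y^-]\big)=\alpha^{Y^+}_{2,4}\big(Z^+[\theta_4Y^+]\big).$$
The two sides are independent, so both are deterministic. A deterministic covariant observable is translation invariant, hence a bounded function $j(p)$ of the momentum. By Step 1, $\|j\|_{L^2}=\|Z\|_*<\infty$.

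Now take $Y^0=\varepsilon v_2$, which is supported in $1\le t\le3$. Free motion fixes $j$. So (17) says that the evolution from time $1$ to time $3$ in the potential
$$\Theta(\varepsilon v_2)-\Theta(0)=\varepsilon\Theta'(0)v_2+O(\varepsilon^2)$$
also fixes $j$. We expand to first order in $\varepsilon$, in the interaction picture centered at time $2$.

**Step 4: $j$ is constant.** If $\hbar>0$, we find that $j(P)$ commutes with
$$B=\int e^{isP^2/2\hbar}\,v(s,x)\,e^{-isP^2/2\hbar}\,ds .$$
The momentum kernel of $B$ is a constant times $\hat v\big((|p|^2-|p'|^2)/2\hbar,\ (p-p')/\hbar\big)$. It is real analytic and not identically zero, so it is nonzero almost everywhere. Hence $j(p)=j(p')$ for almost every pair $(p,p')$.

If $\hbar=0$, put $B(x,p)=\int v(s,x+sp)\,ds$. We find that $\nabla_xB(x,p)\cdot\nabla j(p)=0$ as a distribution in $p$, for every $x$. The function $B(\cdot,p_0)$ has compact support. If it is not identically zero, its gradients span $\mathbb R^d$, and so $\nabla j=0$ near $p_0$.

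If $B(\cdot,p_0)\equiv0$, then $\hat v(k\cdot p_0,k)=0$ for all $k$. In that case $\omega-k\cdot p_0$ divides the lowest nonzero homogeneous Taylor term of $\hat v$. There are finitely many such $p_0$, and none if $\int v\ne0$. Under our assumptions their complement is connected, so $j$ is constant.

In both cases $j$ is constant and square integrable, so $j=0$. Thus $Z=0$, which proves (E). ∎
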